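\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[OT2,T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bq}{\mathbb Q}\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}\newcommand{\bc}{\mathbb C}
\newcommand{\co}{\mathcal O}\newcommand{\ce}{\mathcal E}
\newcommand{\ca}{\mathcal A}\newcommand{\cc}{\mathcal C}
\newcommand{\cg}{\mathcal G}\newcommand{\cv}{\mathcal V}
\newcommand{\fp}{\mathfrak p}\newcommand{\ft}{\mathfrak t}
\newcommand{\fX}{\mathfrak X}\newcommand{\bs}{\mathbf s}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}
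\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[The equivariant conjecture of Birch and Swinnerton-Dyer]{The equivariant conjecture of Birch and Swinnerton-Dyer for elliptic curves with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $E$ be an elliptic curve over a number field $F$ whose endomorphism ring is the maximal order $\co_K$ of an imaginary quadratic field, and let $F'/F$ be a finite Galois extension with group $G$. Assuming only that $L(E/F',1)\neq0$, we prove the equivariant Tamagawa number conjecture for $E/F'$ with coefficients in $\co_K[G]$. The group $G$ may be non-abelian, the ramification is arbitrary, and no prime is excluded.
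\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider an elliptic curve $E$ over a number field $F$ with $\mathrm{End}_F(E)=\co_K$ for an imaginary quadratic field $K$, and a finite Galois extension $F'/F$ with group $G$. The arithmetic invariants of $E/F'$ are modules over $\co_K[G]$, and the equivariant Tamagawa number conjecture \cite{BuF} refines the conjecture of Birch and Swinnerton-Dyer accordingly. For trivial $G$ the refinement is due to Gross \cite{Gr}. When $F(E_{tors})/K$ is abelian one can attack it with elliptic units. Following Coates and Wiles \cite{CW} and Rubin \cite{Ru}, Burungale and Flach \cite[Thm.~1.1]{BF} proved Gross' conjecture for such curves, at all primes, if $L(E/F,1)\neq0$.

In this paper we drop the hypothesis on $F(E_{tors})$ and enlarge the coefficient ring from $\co_K$ to $\co_K[G]$ for an arbitrary $G$. The main difficulty lies at the primes which divide $|G|$ and do not split in $K$.

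Let $h_1(E/F')$ be the motive whose realizations are the Tate modules of $E/F'$, regarded as a motive over $F$ with an action of $K[G]$. The conjecture \cite[Conj.~4]{BuF} for this motive asserts the vanishing of a class
$$T\Omega(h_1(E/F'),\co_K[G])\in K_0(\co_K[G],\br),$$
which compares the values at $s=1$ of all twists of the Hecke L-function of $E$ by representations of $G$ with periods and with the Selmer complex of $E/F'$. We make this explicit in section \ref{sec:prelim}.

\begin{theorem}\label{main}
Let $E/F$ be an elliptic curve over a number field with CM by $\co_K$ over $F$. Let $F'/F$ be a finite Galois extension with group $G$ such that $L(E/F',1)\neq0$. Then $E(F')$ and $\Sha(E/F')$ are finite and
$$T\Omega(h_1(E/F'),\co_K[G])=0.$$
\end{theorem}

\begin{remark}
For $G=1$ the computations of \cite[\S2]{BF} turn Theorem \ref{main} into the formula of \cite[Thm.~1.1]{BF}. That theorem is thus the case where $G=1$ and $F(E_{tors})/K$ is abelian.
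\end{remark}

\begin{corollary}\label{cor}
Let $E/F$ be an elliptic curve with CM over $\bar F$ by any order of $K$, and let $F'/F$ be Galois with group $G$ and $L(E/F',1)\neq0$. Then the $p$-part of the equivariant Tamagawa number conjecture for $(h_1(E/F'),\bz[G])$ holds for every prime $p$, except possibly when $K\not\subset F$ and $p=2$ ramifies in $K$.
\end{corollary}

\begin{proof}
The conjecture is invariant under isogeny. If $K\subset F$ it therefore follows from Theorem \ref{main} by restriction of scalars. Otherwise $h_1(E/F')\otimes K$ is the Weil restriction of the motive of $E$ over the Galois $G$-algebra $F'\otimes K$. So Theorem \ref{main} shows that the class vanishes after extension of scalars to $\co_K[G]$. This extension is injective on $p$-parts if $K$ is tame at $p$, by Taylor's fixed point theorem \cite[Ch.~8]{Ta}.
\end{proof}

\noindent This applies to every CM elliptic curve over $\bq$ and every Galois number field over which it has analytic rank zero. We do not settle the exceptional case of Corollary \ref{cor}, and we prove no leading term formula in positive rank.

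\medskip
{\em Remarks on the proof and related work.}
We deduce Theorem \ref{main} from a non-commutative main conjecture in the style of Fukaya and Kato \cite{FK} (Theorem \ref{mc}). No Euler system is available over a general $F$. Instead we construct the image of the expected zeta element in local cohomology at $p$ (section \ref{sec:zeta}). This combines the equivariant Eisenstein classes of Kings and Sprang \cite{KS} (see also \cite{BCG}) with the symmetric powers used by Fargues \cite{Fa}, following Deligne, in local class field theory. The leading term of this element at the trivial character is found by the method of Dasgupta and Spie\ss\ \cite{DS}, see also Hirose \cite{Hi}. Its derivatives at auxiliary primes, in the spirit of Kolyvagin and with the ultraprimes of Sweeting \cite{Sw}, are polynomials. We identify them with Selmer determinants by unique factorization, using elliptic units only to rule out a permutation of the factors. At non-split primes we also need signed local conditions, as in Kobayashi \cite{Ko} and Lei--Loeffler--Zerbes \cite{LLZ}. We show that they exist for arbitrary coefficients near the boundary of weight space (section \ref{sec:local}).

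The passage to non-abelian groups follows the strategy of Burns and Kato, carried out for totally real fields by Ritter and Weiss \cite{RW} and Kakde \cite{Kak}. We obtain the congruences from a fixed point formula rather than from $q$-expansions. Earlier non-abelian results for CM curves at ordinary primes concern the division tower \cite{BV} and transfer congruences over CM fields \cite{Bo}, \cite{Ki}. For Tate motives over abelian extensions of $K$ see Bullach and Hofer \cite{BH}. In analytic rank one, Castella \cite{Ca} extends \cite{BF} at certain split primes, and the preprint \cite{OA} treats the non-equivariant formula over $\bq$.

\section{Preliminary reductions}\label{sec:prelim}

In this section we state the main conjecture, deduce Theorem \ref{main} from it, and compute the leading terms of its algebraic side.

Fix $K\subset\bc$, a prime $\fp\mid p$ of $K$, and an isomorphism $\bc\simeq C:=\bc_p$ inducing $\fp$. Put $k=K_\fp$. Let $K_\infty$ be the compositum of the $\bz_p$-extensions of $K$ unramified outside $\fp$. The logarithm on local units identifies $\Gamma=\Gal(K_\infty/K)$ with a lattice in $k$, and all decomposition groups in $\Gamma$ are infinite. Put $\Lambda=\bz_p[[\Gamma]]$, with tautological character $\xi$. Coefficients are tacitly extended to contain the values of the characters under discussion. Galois characters are viewed as id\`ele class characters, uniformizers corresponding to geometric Frobenius elements $\Fr_v$.

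\subsection{Periods}
Let $E_0=\bc/\co_K$. The basis $1$ of $T_\fp E_0=\co_k$ and the Hodge--Tate map identify $C(-1)$ with $\mathrm{Lie}\,E_0=\bc$. A representation $V$ over a finite extension of $k$ in $C$ has {\em weight one} if an open subgroup acts through the character of $T_\fp E_0$. For such a representation of $G_K$ we have $H^1_f(K_v,V)=0$ for $v\neq\fp$, and
$$\exp:(C(-1)\otimes_kV)^{G_k}\xrightarrow{\sim}H^1_f(k,V).$$
The inverse of $\exp$ and our trivialization of $C(-1)$ give a map
$$\per_V:\det H^1_f(k,V)\to\det V\otimes C.$$
If $V$ is induced from the Tate module of a CM elliptic curve, this is the determinant of the complex period map. Indeed, all conjugates of the curve over $K$ are isogenous to $E_0$ over $\bc$.

\subsection{The main conjecture}
Let $H/K$ be a finite Galois extension and $\cg=\Gal(HK_\infty/K)$. Let $S$ be a finite set of primes of $K$ containing those above $p$ and those ramified in $H$. Let $c$ be an odd prime number, prime to $S$ and unramified in $H/\bq$. Put
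$$L_{S,c}(V)=\prod_{v\mid c}\det(1-Nv\Fr_v|V)\cdot L_S(V,0),\qquad
\cc(M)=\mathrm{fib}\Big(R\Gamma(G_{K,S\cup c},M)\to\bigoplus_{v\in S}R\Gamma(K_v,M)\Big),$$
and let $\partial:H^1(K_v,M)\to H^2(\cc(M))$ be the connecting map. By Poitou--Tate duality and the Euler characteristic formula, $\cc(\bz_p[[\cg]])$ is represented by free modules of ranks $r$ and $r+1$ in degrees $1$ and $2$. Choose such a representative, with matrix $D$. If $\cg$ acts on a free module $M$ of rank $n$ over a commutative ring, then $\cc(M)=[M^r\xrightarrow{D}M^{r+1}]$ and we define
$$Y(M):{\bigwedge}^nH^1(k,M)\to\det M,\qquad b_1\wedge\dots\wedge b_n\mapsto\det(D\,|\,\partial b_1,\dots,\partial b_n).$$

\begin{theorem}\label{mc}
One can choose $D$ so that
\begin{equation}\label{eq:mc}
Y(V)|_{\det H^1_f(k,V)}=L_{S,c}(V)\cdot\per_V
\end{equation}
for every representation $V$ of $\cg$ induced from a character of weight one of an open subgroup.
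\end{theorem}

Changing $S$ or $c$ modifies $\cc$ by two-term complexes with differential $1-\Fr_v$ or $1-Nv\Fr_v$. We always transport the bases accordingly. Both sides of \eqref{eq:mc} then change by the same nonzero Euler factors, so we are free to vary $S$ and $c$.

\begin{prop}\label{reduction}
Theorem \ref{mc} for all $\fp$ implies Theorem \ref{main}.
\end{prop}

\begin{proof}
The module $M=\Ind_{F'}^KT_\fp E$ is free over $\co_k[G]$, and is a $\cg$-module for suitable $H$. For a representation $\rho$ of $G$ put $V_\rho=M\otimes_G\rho$. If $\rho$ is induced from a character of a cyclic subgroup, then $L(V_\rho,s)$ occurs in a factorization of $L(E/F',s+1)$ into entire functions. By Artin induction all values $L(V_\rho,0)$ are therefore finite and nonzero. By Brauer induction \eqref{eq:mc} holds for every $V_\rho$. In particular $H^1(\cc(V_\rho))=0$ and $\partial$ maps $H^1_f(k,V_\rho)$ isomorphically to $H^2(\cc(V_\rho))$. So the Selmer group of $V_\rho$ vanishes, and $E(F')$ and $\Sha(E/F')_{\fp^\infty}$ are finite.

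Apart from the modification at $c$, the complex $R\Gamma_c$ of \cite[\S3]{BuF} is the fibre of the map $\cc(M)\to M$ at the infinite place. Its determinant is compared with the fundamental line by means of $\partial\circ\exp$ and the Euler factors at $S$. The conjecture thus says two things. First, $(L_{S,c}(V_\rho)\per_{V_\rho})_\rho$ is rational over $K[G]$. This follows by Brauer induction from Deligne's conjecture for Hecke characters \cite{Ku}. Second, for each $\fp$ this element comes from an isomorphism $[\cc(M)]\simeq[M]$ of virtual $\co_k[G]$-modules. By \eqref{eq:mc} the matrix $D$ provides one. Finally, the resulting formula for the order of $\Sha(E/F')_{\fp^\infty}$ shows that this group vanishes for almost all $\fp$.
\end{proof}

\subsection{Leading terms}
From now on $F$ denotes any finite extension of $K$, of degree $n$. For a character $\chi:G_F\to R^\times$ we write $Y(\chi)=Y(\Ind\chi)$ and trivialize $\det\Ind\chi$ by coset representatives. By Shapiro's lemma we may let $S$ be a set of places of $F$. Call $S$ {\em large} if it generates the ray class group of $F$ modulo $c$ and contains a place not above $\fp$. Let $\ce$ be the group of $S$-units congruent to $1$ modulo $c$. It is free of rank $n+|S|-1$.

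Let $R$ be local, $I\subset R$ an ideal, $\Sigma\subsetneq S$, and $b=(b_1,\dots,b_n)$ a tuple in $H^1(F_\fp,R(\chi))$. If $\chi\equiv1$ modulo $I$ and $|\Sigma|=|S|-1$, then the reductions $\bar b_i$ and the $\chi_v-1$ for $v\in\Sigma$ are homomorphisms from $\ce$ to $R/I$ and $I/I^2$. Let $\Reg(\chi,b)\in I^{|\Sigma|}/I^{|\Sigma|+1}$ be their determinant.

\begin{lemma}\label{leadY}
Suppose that $\chi_v\equiv1$ modulo $I$ for $v\in\Sigma$. Then $Y(\chi)(b)\in I^{|\Sigma|}$ and
$$Y(\chi)(b)\equiv\pm\det\big(D_\Sigma\,|\,\partial b\,|\,\partial(\chi_v-1)_{v\in\Sigma}\big)\mod I^{|\Sigma|+1},$$
where $D_\Sigma$ represents the complex over $R/I$ defined like $\cc$ but with $\tau_{\geq1}R\Gamma(F_v,-)$ for $v\in\Sigma$. If $S$ is large and $\Reg(\chi,b)$ is defined, the right hand side is $\Reg(\chi,b)$ times an element of $\bz_p^\times$.
\end{lemma}

\begin{proof}
Since $\Sigma\neq S$, the groups $H^0(F_v,R/I)$ for $v\in\Sigma$ give part of a basis of $\cc^1/I$. The differential of a lift of the vector for $v$ is its Bockstein $\pm\partial(\chi_v-1)$. The remaining columns form $D_\Sigma$. If $S$ is large, duality and Kummer theory give $H^2(\cc(\bz_p))=\Hom(\ce,\bz_p)$, and $\partial$ is restriction to $\ce$.
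\end{proof}

\section{Local zeta elements and their reciprocity law}\label{sec:zeta}

In this section we construct the analytic counterpart $Z$ of $Y$ and prove its three basic properties. Throughout $S$ is large and $\chi$ is unramified outside $S$. The coefficient ring $R$ is a finite $\bz_p$-algebra, and we pass to limits without comment. Cohomology is \'etale cohomology of diamonds over $C$ \cite{Sc2}. Equivariant cohomology is taken for groups with the discrete topology.

\subsection{Symmetric powers}
Let $v\mid\fp$, $L=F_v$ and $d=[L:k]$. Let $\cv_v$ be the universal cover of the formal group $\hat E_0\otimes_{\co_k}\co_L$, and $\cv_v^\times=\cv_v\setminus0$. Let $X_L$ be the relative Fargues--Fontaine curve, $\infty\in X_k$ the point defined by $C$, and $\infty_\sigma\in X_L$ the $d$ points above it. We use the following facts from \cite{SW} and \cite[\S\S2,3]{Fa}.
\begin{itemize}
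\item[a)] One has $\cv_v=H^0(X_L,\co(\sum\infty_\sigma))$. The constants $L$ form the rational Tate module, and the value at $\infty_\sigma$ is the coordinate $z_\sigma$ of the logarithm.
\item[b)] The space $\cv_v^\times$ is a connected $L^\times$-torsor over the space $\Div_L^d$ of divisors of degree $d$. The map $m:(\Div^1_L)^d\to\Div_L^d$ is proper and quasi-pro-\'etale, and its geometric fibres are orbits of $S_d$.
\item[c)] The space $\Div^1_L$ carries a $G_L$-torsor. The sections of the local system attached to $\chi$ are the functions $f$ on the nonzero sections of a line bundle of degree one with $f(us)=\chi(u)^{-1}f(s)$ for $u\in L^\times$.
\end{itemize}
By b), any sheaf $\mathcal M$ on $\Div^d_L$ is the sheaf of $S_d$-invariants of $Rm_*m^*\mathcal M=m_*m^*\mathcal M$. So summation over $S_d$ defines a trace map. By c), $\chi^{\boxtimes d}$ descends to a local system which is trivial on $\cv_v^\times$. We trivialize it at the point $1$, where its stalk is the determinant of the induced representation. Write $R_\chi$ for $R$ with action $\chi^{-1}$. For $b_1,\dots,b_d\in H^1(L,R(\chi))$ the trace of $b_1\boxtimes\dots\boxtimes b_d$ gives a class
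$$\beta_v\in H^d_{F_v^\times}(\cv_v^\times,R_\chi).$$
For $v\in S$ not above $\fp$ put $d=0$ and $\cv_v=F_v$, and let $\beta_v$ be the function $\chi_v^{-1}$.

\subsection{The construction}
Let $\tilde A=\varprojlim E_0\otimes_{\co_K}\mathfrak a$, where $\mathfrak a$ runs through the ideals of $F$ supported in $S$. The group $\ce$ acts on $\tilde A$. The product $\cv=\prod_{v\in S}\cv_v$ is open in $\tilde A$, being the preimage of a union of residue polydiscs. The character $e(x)=\exp(2\pi i\Tr_{F/\bq}(x)/c)$ of $\mathfrak a/c\mathfrak a$ defines an $\ce$-equivariant local system $\mathcal F$ of rank one over $\bz_p[\mu_c]$ on $\tilde A$. It is trivial on $\cv$, and it has no cohomology on $\tilde A$. We obtain an equivariant map
$$\Eis:R\Gamma_c(\cv\setminus0,R)\to R\Gamma_c(\tilde A\setminus0,\mathcal F\otimes R)=R\otimes\bz_p[\mu_c][-1],$$
which is left inverse to the boundary map from the point $0$.

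Here compact supports have the following meaning. Choose continuous proper maps $\varrho_v:\cv_v\to\br\cup\{\infty\}$ with $\varrho_v^{-1}(\infty)=0$ and $\varrho_v(gx)=\varrho_v(x)+\ord_v(g)$. For $v\mid\fp$ one gets such a map by averaging and rescaling $\log(-\log\max|x_i|)$, for coordinates $x_i$ on the tilt. The supports are the preimages of compact sets. The generator of $H^1_c(\br)$ pulls back to an equivariant class $\tau_v$ of degree one with compact support on $\cv_v^\times$. It is the boundary of $1\in H^0(\{0\})$.

Since $\prod_{v\in S}\chi_v$ is trivial on $\ce$, we can define
$$Z(\chi)(b)=\Big\langle\Eis\Big(\prod_{v\in S}\beta_v\tau_v\Big),[\ce]\Big\rangle,$$
where $[\ce]$ generates $H_{n+|S|-1}(\ce,\bz)$. Here the tuple $b$ is {\em adapted}: it consists of $[F_v:k]$ classes at each $v\mid\fp$. Multiplication by $S$-units shows that $Z$ is unchanged if $e$ is replaced by a nontrivial power, so its values lie in $R$. It is multilinear and antisymmetric in $b$ and commutes with change of $R$. We extend it by zero to the other summands of the tensor power of $H^1(F_\fp,R(\chi))$.

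\subsection{Leading terms}
\begin{prop}\label{leadZ}
Let $b$ be adapted and $\Sigma\subsetneq S$. There is an integer $N>0$, depending only on $F_\fp$, with the following properties.
\begin{itemize}
\item[a)] If $\chi_v\equiv1$ modulo $I_v$ for $v\in\Sigma$, then $N\cdot Z(\chi)(b)\in\prod_{v\in\Sigma}I_v$. One can omit $N$ if no place of $\Sigma$ divides $\fp$.
\item[b)] If $\chi\equiv1$ modulo $I$, then $N\cdot Z(\chi)(b)\equiv\pm N\cdot\Reg(\chi,b)$ modulo $I^{|S|}$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose $\chi_v\equiv1$ modulo $I_v$, and let $\alpha_v\in H^d(F_v^\times,R/I_v)$ be the cup product of the $\bar b_i$ at $v$. Its pullback by $m$ is $\prod_i\sum_j\mathrm{pr}_j^*\bar b_i$. The number $w$ of roots of unity in $F_v$ kills $H^2(F_v,R/I_v)$, hence all terms in which some $j$ is repeated. Taking the trace gives $w\,d!\,\alpha_v=w\,d!\,\bar\beta_v$. Let $N$ be the product of these integers over $v\mid\fp$, and suppress it from the notation.

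Modulo $I_v$ the class $\beta_v\tau_v$ is now the boundary of $\pm\alpha_v$. Combine the triangle $R\Gamma_c(\cv_v^\times)\to R\Gamma_c(\cv_v)\to R\Gamma(\{0\})$ with the sequence $I_v\to R\to R/I_v$. It follows that the image of $\beta_v\tau_v$ on $\cv_v$ lifts to a class with coefficients in $I_v$ whose restriction to $0$ is, up to sign, the Bockstein of $\alpha_v$. Modulo $I_v^2$ this Bockstein is $\pm(\chi_v-1)\cup\alpha_v$. The product of the lifts with the remaining classes is still supported away from $0$, because $\Sigma\neq S$. This gives a). In case b) the one remaining class is the boundary of $\pm\alpha_{v_0}$. So modulo $I^{|S|}$ the product is the boundary of $\pm\prod_S\alpha_v\prod_\Sigma(\chi_v-1)$, and $\Eis$ returns this class.
\end{proof}

\subsection{The reciprocity law}
\begin{prop}\label{reciprocity}
For a suitable choice of $[\ce]$ and every $\chi$ of weight one, the restriction of $Z(\chi)$ to $\det H^1_f$ is $L_{S,c}(\Ind\chi)\cdot\per_{\Ind\chi}$.
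\end{prop}

\begin{proof}
We extend coefficients to the completed structure sheaf $\hat\co$. The trace and $\Eis$ extend to $\co^+/p^j$, the latter up to almost isomorphism by the primitive comparison theorem \cite{Sc1}.

We first compute the image of one class $\exp(a)$ on $\Div^1_L$. Put $\mathcal L=\co(\infty)$ on $X_k$. Let $\mathbb V$ be the local system on $\Div_k^1$ whose fibre at $\mathsf D$ is the line of sections of $\mathcal L$ vanishing on $\mathsf D$. Choose a finite extension $L'$ of the completed maximal unramified extension of $L$ over which $\hat E_0$ is defined and $\chi$ is the character of its Tate module. On the corresponding \'etale cover, $\chi$ becomes $\mathbb V$ and $\exp(a)$ becomes the Kummer torsor
$$\{s\in H^0(\mathcal L):s|_{\mathsf D}=a\}.$$
Push it out to $\mathbb V\otimes\hat\co=\mathcal L(-\mathsf D)|_\infty$. Where $\mathsf D\neq\infty$, the result is trivialized by $s\mapsto s|_\infty$, and this trivialization descends. Near $\infty_\sigma$ the cover splits, and $a$, having coefficients in $L'$, extends to a constant section of $\mathcal L$ on a neighbourhood of $\mathsf D$ and $\infty$. There the torsor is trivialized by $s\mapsto(s-a)|_\infty$. Hence the image of $\exp(a)$ is a sum of classes supported at the $\infty_\sigma$, namely
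$$\pm\sigma(a)\,[1/z(s)]\otimes s.$$
Here $s$ is a basis of $\mathbb V$, $z(s)$ is its value at $\infty$, and the bracket denotes the class in local cohomology.

Now form the external product of $\exp(a_1),\dots,\exp(a_d)$. A term in which two factors are supported at the same point changes sign under a transposition, so its trace is zero. The other terms lie above $\sum\infty_\sigma$, where $m$ is \'etale. Near $1$, write a point of $\cv_v^\times$ as $s=\prod s_\sigma$, with $s_\sigma$ a section of $\co(\infty_\sigma)$ close to $1$. Then
$$z_\sigma(s)=\prod_\tau s_\tau(\infty_\sigma),\qquad z(N_{L/k}s_\sigma)=\prod_\tau s_\sigma(\infty_\tau).$$
These two functions differ by a unit, and the product of the units over $\sigma$ is $1$. So the image of $\beta_v$ is the equivariant class supported on $L^\times\subset\cv_v^\times$ which is
$\pm\det(\sigma a_i)\,[1/\prod_\sigma z_\sigma]$ near $1$. Taking all $v\in S$ together, we obtain $\pm\per$ times the class
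\begin{equation}\label{cycle}
\phi\cdot\Big[1\Big/\prod_\sigma z_\sigma\Big],\qquad\phi(x)=N_{F_\fp/k}(x)\prod_{v\in S}\chi_v(x)^{-1},
\end{equation}
where $\phi$ is a locally constant function on $F_S^\times$.

Multiplication by the $\tau_v$ and evaluation on $[\ce]$ amount to cutting $\phi$ off to a fundamental domain and evaluating on the fundamental class of the group $\ce_0$ of units in $\ce$, as in \cite{DS}. We are then dealing with coherent classes at finitely many torsion points of an abelian variety $A=E_0\otimes\mathfrak a$, and we may compute over $\bc$. By Serre duality, $\Eis$ evaluates at these points the unique class in $H^{n-1}(A\setminus0,\ce_0;\mathcal F^{-1}\otimes\Omega^n)$ with residue one. This is the Eisenstein--Kronecker class of lowest weight attached to the function $e$. By \cite[\S3]{KS}, its value on a locally constant $\ce_0$-invariant function $\phi_0$ with compact support in $F_S^\times$ is
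$$\pm\sum_{x\in\co_{F,S}/\ce_0}\frac{e(x)\phi_0(x)}{N_{F/K}(x)\,|N_{F/K}(x)|^{2s}}\bigg|_{s=0}.$$
By \eqref{cycle} we have $\phi(x)/N_{F/K}(x)=\chi(x\co_{F,S})$. Since $S$ is large, every ideal of $\co_{F,S}$ is principal, and its generators modulo $\ce$ form a torsor under $(\co_F/c)^\times$. The sum of $e$ over these generators is a product over $v\mid c$, with factor $Nv-1$ if $v$ divides the ideal and $-1$ otherwise. The total is $\pm L_{S,c}(\Ind\chi)$. None of the signs depends on $\chi$.
\end{proof}

\subsection{Transfer congruences}
Let $G=\Gal(H/K)$, let $B$ be a finite abelian group with a homomorphism $G_{K,S}\to B$, and put $\Lambda'=\Lambda[B]$. Assume that $S$ is large for all subfields of $H$ containing $K$. Let $b\in H^1(k,\Lambda'[G])$. For $U\subset G$, coset representatives $g$ give both a basis of the module induced from $\Lambda'[U^{ab}]$ and a tuple $(bg)$ in its cohomology. We obtain elements $Y_U(b),Z_U(b)\in\Lambda'[U^{ab}]$, independent of the representatives.

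A {\em cyclic pair} consists of subgroups $U\lhd V$ such that $P=V/U$ is a nontrivial cyclic $p$-group. We write $P_1=U_1/U$ for its subgroup of order $p$, and $\ft$ for the image of $\Tr_P$ on the group ring of $U^{ab}$. Let $\ver$ be the ring homomorphism given by the transfer $U_1^{ab}\to U^{ab}$ and by the $p$-th power map on $\Gamma\times B$.

\begin{prop}\label{transfer}
For every cyclic pair we have
$$Y_U(b)\equiv\ver Y_{U_1}(b),\qquad Z_U(b)\equiv\pm\ver Z_{U_1}(b)\mod\ft,$$
with a sign independent of $b$. The first congruence holds for the determinants of any square matrix over $\Lambda'[G]$.
\end{prop}

\begin{proof}
We work modulo $p^j$, absorb finite quotients of $\Gamma\times B$ into $G$ and $U$, and pass to the limit.

The first congruence is Wall's (cf.\ \cite{RW}). Write the matrix entries as sums of group elements. The determinant over $U$ is then a signed sum over the matchings in a bipartite graph on which $P$ acts freely. Free orbits of matchings contribute to $\ft$. The matchings fixed by $P_1$ are those for $U_1$, and the weights correspond under $\ver$. The signs agree unless the stabilizer has order $2$, and then they do not matter.

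For the second, let $F$ and $F_1$ be the fixed fields of $U$ and $U_1$, of degrees $n$ and $n_1$. Let $R$ be the group ring of $U^{ab}$, and let $\Br:R\to R^\circ$ be the linear projection to the group ring of $(U^{ab})^{P_1}$. It induces an isomorphism on Tate cohomology for $P$. For $p=2$ all classes below are twisted by the evident orientation characters. For a finite $P$-set $J$, let $\varepsilon_J$ be the Euler class of $\br^J/(\br^J)^{P_1}$. It is invertible in Tate cohomology.

{\em The local classes.} Let $\mathsf T$ be the $G$-torsor over $\Div^1_k$, so that $b\in H^1(\mathsf T,\bz_p)$. Put
$$\mathsf Y=\mathrm{Map}_U(G,\mathsf T)\simeq\mathsf T^{\,U\backslash G}.$$
The group $P$ permutes the factors freely, and $\mathsf Y^{P_1}$ is the analogous space $\mathsf Y_1$ for $U_1$. The class $\beta_U=\prod_{v\mid\fp}\beta_v$ is obtained from $\theta=b^{\boxtimes n}$ in two steps: take the trace for the kernel of $U\wr S_n\to U^{ab}$, and pull back to $\prod_{v\mid\fp}\cv_v^\times$. The map used for the pullback sends $1$ to the image of a $P$-fixed point. By connectedness it is $P$-equivariant and compatible with the map for $F_1$. The class $\theta$ is pulled back from the equivariant class of the origin in the $p$-completed torus $(B\bz_p)^{U\backslash G}$. Thus $\theta$ and $\beta_U$ are $P$-equivariant classes, and $\theta|_{\mathsf Y_1}=\pm\varepsilon_{U\backslash G}\,\theta_1$. We claim that, in Tate cohomology and after multiplication by an element of $\Lambda\setminus p\Lambda$,
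\begin{equation}\label{localsmith}
\Br(\beta_U|_{F_1})=\pm\varepsilon_{U\backslash G}\ver\beta_{U_1}.
\end{equation}

To prove this we may replace $\Div^1_k$ by the simplicial profinite set $BG_k$. Indeed, the Borel construction of the $G_k$-torsor maps to both. On the quotients of powers considered above, its projection to the geometric side has fibres $(EG_k)^n/Q$ for finite groups $Q$ with a fixed vertex, and these are contractible. So all our classes are pulled back from the simplicial model.

Pull \eqref{localsmith} back from $\mathsf Y_1/(U_1\wr S_{n_1})$ to $\mathsf Y_1/U^{n_1}$. Both traces become sums over the sheets of unramified coverings. The sheets for $U$ which are fixed by $P_1$ are the sheets for $U_1$, and $P$ acts freely on the others. Hence \eqref{localsmith} holds after this pullback.

It remains to see that the pullback is injective after localizing $\Lambda$ at $(p)$. There the local $H^0$ and $H^2$ vanish, even residually, so $R\Gamma(k,\Lambda'[G])$ is a free module placed in degree one. By d\'ecalage \cite[I.4.3]{Il} both spaces have cohomology only in degree $n_1$. The first has a basis of $R^\circ$-lines indexed by the $P_1$-stable subsets of cardinality $n$ of a free $P$-set $J$. The second has a basis of lines indexed by the $P_1$-maps $U\backslash G\to J$. The pullback sends a subset to the sum, with unit coefficients, of the bijections onto it. A subset with stabilizer $P'$ is the image of a $P'$-equivariant bijection. So the pullback has a $P$-equivariant retraction, and \eqref{localsmith} follows.

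{\em The global classes.} The functions $\beta_v$ for $v\nmid\fp$ restrict to the transfers of those for $F_1$. The product of the $\tau_v$ restricts to $\pm\varepsilon_S$ times that for $F_1$. The map $\Eis$ commutes with restriction to $\tilde A_{F_1}\subset\tilde A_F$, with $e$ replaced by $e^p$. Now $Z_U(b)$ is the integral of a $P$-equivariant class over the torus $\ce\otimes\br/\ce$. Since $S$ is large for $F_1$ and $F/F_1$ is unramified outside $S$, Hilbert's Theorem 90 gives $H^1(P_1,\ce)=0$. The fixed locus of $P_1$ is therefore the torus for $F_1$. By the unit theorem its normal bundle has Euler class $\pm\varepsilon_{U\backslash G}\,\varepsilon_S$. As $P$ acts freely elsewhere, the localization formula gives the congruence after multiplication by an element of $\Lambda\setminus p\Lambda$. Such an element is not a zero divisor on $\hat H^0(P,\Lambda'[U^{ab}])$.
\end{proof}

\section{Local conditions at $\fp$}\label{sec:local}

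The reciprocity law evaluates $Z$ only on the subspaces $H^1_f$. In this section we interpolate these subspaces in two ways.

Let $\fX$ be the variety of locally $k$-analytic characters of the lattice $\co_k\Gamma$. Over $C$ it is an open disc, and the finite order characters are the zeros of an unbounded function \cite{ST}. Hence the supremum norm $\|\cdot\|$ is multiplicative on bounded functions, and such functions are determined by their values at torsion points. Fix a character $\psi_0\in\fX$ of weight one. For a representation $M$ of $G_k$ with finite image put $\mathbb H(M)=H^1(k,M\otimes\Lambda(\xi))$. The group $H^2(k,M\otimes\xi)$ vanishes at every point of $\fX$, so $\mathbb H(M)$ specializes to $H^1$ there.

Suppose that $p$ does not split, and let $\bar\sigma$ be the conjugate embedding of $k$. For $V=M\otimes\xi$ with $\xi\in\fX$ put
$$H^1_{an}(V)=\ker\big(H^1(k,V)\to H^1(k,V\otimes_{k,\bar\sigma}C)\big).$$
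The Sen operator at $\bar\sigma$ vanishes on $\fX$, so the targets form a vector bundle of rank $\dim M$ \cite{Se}. In weight one the map is the dual exponential, so it is surjective with kernel $H^1_f$. At torsion points it is also surjective. There, by Tate's theorem, the kernel for $M=\Ind_L^k1$ consists of the locally $k$-analytic homomorphisms on $L^\times$. Thus the kernels define a subbundle $\lambda(M)$ of rank $\dim M$ in the torsion free quotient of $\mathbb H(M)\otimes\co_\fX$. Write $\Gamma=\Gamma_1\times\Gamma_2$, with $\Gamma_1$ the cyclotomic quotient.

If $p$ splits, put $H^1_{an}=H^1$, let $\lambda(M)$ be the whole bundle, and put $\Gamma_1=\Gamma$. In both cases let $\ca_1$ be the $p$-adic completion of $\bz_{p^2}[[\Gamma_1]]_{(p)}$, and let $\ca=\ca_1[[\Gamma_2]]$, with $p$-adic norm $|\cdot|_\ca$.

\begin{prop}\label{signed}
There are direct summands $\bs(M)\subset\mathbb H(M)\otimes_\Lambda\ca$ of rank $\dim M$, functorial in the lattice $M$, and an infinite set $\mathcal N$ of finite order characters of $\Gamma_1$, with the following property. For every $\xi_0\in\fX(\bar\bq_p)$ the specialization of $\bs(M)$ at $\xi_0|_{\Gamma_2}$ is spanned by overconvergent vectors, and their values at $\xi_0\eta$ lie in $H^1_{an}$ for almost all $\eta\in\mathcal N$. The conjugate of $\bs$ over $\bz_p$ has the same property, for another set $\mathcal N$.
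\end{prop}

\begin{proof}
We may assume that $p$ does not split. For any $p$-adic lattice $M$ let $\mathbf D$ be the cyclotomic $(\varphi,\bz_p^\times)$-module of $\Ind_k^{\bq_p}M$, in the variable $X$. Iwasawa cohomology is $\mathbf D^{\psi=1}$. The map $1-\varphi$ becomes an isomorphism onto $\mathbf D^{\psi=0}$ over the completed localization of the Iwasawa algebra at $p$, and similarly over its overconvergent subring \cite[\S\S I.5, V.1]{Co}. Consequently $H^1(k,M\otimes\bz_p[[\Gamma_1]])\otimes\ca_1$ is induced to $\Gamma_1$ from the $(1+p^3\bz_p)$-module $(1+X)\varphi^3(\mathbf D)$.

Since $k\subset\bq_{p^2}(\mu_{p^3})$, the quadratic algebra $\mathbf D(\Ind_k^{\bq_p}\bz_{p^2})$, which acts on $\mathbf D$, is split. Its two idempotents $\epsilon_1,\epsilon_2$ are fixed by $1+p^3\bz_p$. The submodules $(1+X)\varphi^3(\epsilon_i\mathbf D)$ induce a functorial decomposition $\bs_1\oplus\bs_2$. It is overconvergent and is compatible with twisting by characters of $\Gamma_1$. Passing to the limit over finite quotients of $\Gamma_2$ gives a decomposition over $\ca$.

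Now absorb $\xi_0$ into $M$, and let $\eta$ have large conductor $p^m$. Consider
$$\mathrm{ev}_\eta:\mathbf D^{(0,r]}\xrightarrow{\theta\circ\varphi^{-m}}\mathbf D_{\mathrm{Sen},m}\to(\mathbf D_{\mathrm{Sen},m}\otimes\eta)_{\bz_p^\times}=H^1(k,M\otimes\eta\otimes_{\bq_p}C).$$
The explicit cocycles of \cite[\S\S I.4, IV.2]{CC} show that on $\mathbf D^{\psi=1}$ this is a nonzero multiple of the natural map. It kills the image of $\varphi$, because $1+p^{m-1}$ acts on $\mathbf D_{\mathrm{Sen},m-1}$ with eigenvalues close to $1$, while $\eta$ is nontrivial on it. So we may apply it after $1-\varphi$.

It sends $(1+X)\varphi^3(\epsilon_ix)$ to the class of $\zeta_{p^m}\cdot\theta\varphi^{3-m}(\epsilon_ix)$. The action of $1+p^{m-3}$ shows in the same way that only one factor of $\bq_p(\mu_{p^3})\otimes\bar\bq_p$ contributes, namely that on which $\zeta_{p^3}=\eta(1+p^{m-3})^{-1}$. On this factor the $\theta\varphi^{3-m}(\epsilon_i)$ are the two idempotents of $k\otimes\bar\bq_p$. Hence one of the $\bs_i$ maps to zero in the $\bar\sigma$-component, and the other maps to zero in the remaining component. Which is which does not depend on $M$. For $M$ with finite image both kernels have dimension $\dim M$, so each $\bs_i$ has that rank. Let $\bs$ be an $\bs_i$ which occurs infinitely often for $\bar\sigma$. Either the $\epsilon_i$ are defined over $\bz_p$, or both conjugation and $\varphi$ interchange them. In the second case both $\bs_i$ occur infinitely often, as one sees by changing the parity of $m$.
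\end{proof}

By functoriality $\bs(\bz_p[G])$ is projective over $\ca[G]$ with the regular character, hence free of rank one. The determinants of $\lambda(\Ind\chi)$ and $\bs(\Ind\chi)$ are adapted.

\begin{corollary}\label{density}
Let $\Phi$ be a polynomial over $\Lambda$ which is homogeneous in the Pl\"ucker coordinates of each of finitely many $\mathbb H(M)$.
\begin{itemize}
\item[a)] One has $\Phi(\lambda)=0$ if and only if $\Phi(\bs)=0$. Both hold if, for $\xi_0=1$ or $\xi_0=\psi_0$, the function $\Phi(\lambda)$ vanishes at $\xi_0\eta$ for all torsion $\eta$ outside a proper closed subset of $\mathrm{Spec}\,\Lambda$.
\item[b)] Let $h=\Phi_1(\lambda)/\Phi_2(\lambda)$, with $\Phi_i$ of equal degrees, be holomorphic on $\fX$ and algebraic over the fraction field of $\Lambda$. Then $\|h\|=|\Phi_1(\bs)/\Phi_2(\bs)|_\ca$.
\end{itemize}
\end{corollary}

\begin{proof}
A nonzero overconvergent element of $\ca_1$ has no zeros near the boundary, and a nonzero element of $\ca$ has nonzero specialization at almost all characters of $\Gamma_2$. So the last condition in a) gives $\Phi(\bs)=0$. Conversely, suppose $\Phi(\bs)=0$. For each $j\in\bz_p$ the function $\Phi(\lambda)$ then vanishes at $\psi_0^j\eta$ for almost all $\eta\in\mathcal N$, unless $j$ lies in a countable set for which $H^1_{an}$ jumps. Some $\eta$ works for uncountably many $j$. The zeros accumulate, so $\Phi(\lambda)=0$.

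By a), the rule $\lambda\mapsto\bs$ defines $|h|_\ca$ for all ratios $h$. Evaluation at torsion points gives $|h|_\ca\leq\|h\|$ for bounded $h$, with equality on $\Lambda$. In b), some nonzero multiple of $h$ by an element of $\Lambda$ is integral over $\Lambda$, hence bounded. So $h$ is bounded, Gauss norms being multiplicative. Clearing denominators extends the inequality to the field generated by $h$ over $\Lambda$. Apply it to $h$ and to $h^{-1}$.
\end{proof}

\section{The Iwasawa main conjecture}\label{sec:mc}

In section \ref{sec:aux} we attach polynomials to $Z$ and $Y$, and in section \ref{sec:factor} we show that they are proportional at characters of finite order. We prove Theorem \ref{mc} for abelian subquotients in section \ref{sec:ab}, and in general in section \ref{sec:nonab}.

\subsection{Auxiliary primes}\label{sec:aux}
Write $\mathsf H=HK^{ab}$ as an increasing union of finite Galois extensions $H_i/K$, where $H_i$ contains $\mu_{p^i}$ and the $i$-th layer of $K_\infty$. All fields $F$ and all Artin representations below come from $\mathsf H$. Fix a non-principal ultrafilter on the indices $i$. An {\em auxiliary prime} of $F$ is a sequence $\ell=(\ell_i)$ of primes, with $\ell_i$ split completely in $H_i$. We choose geometric Frobenius elements $\phi_\ell$, and generators $\sigma_\ell$ of tame inertia matching a fixed basis of $\bz_p(1)$.

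For a finite set $Q$ of auxiliary primes the complexes $\cc$ are given by matrices of bounded size. We take limits of these matrices, and of all other objects, along the ultrafilter. Modulo each power of the maximal ideal this is an ultraproduct of finite groups, so duality and exact sequences are preserved. In the limit $H^1(F_\ell,\bz_p)$ is free on the basis $\sigma^*_\ell,\phi^*_\ell$ dual to $\sigma_\ell,\phi_\ell$. Put $a_\ell=x_\ell\sigma^*_\ell+y_\ell\phi^*_\ell$, with variables $x_\ell,y_\ell$.

\begin{lemma}\label{family}
There is a limit of characters $\eta:G_F\to\bz_p[[x_\ell,y_\ell:\ell\in Q]]^\times$ which is trivial at $S$ and satisfies $\eta(\sigma_\ell)=1+x_\ell$ and $\eta(\phi_\ell)=1+y_\ell$. It is unramified outside $Q$ and a finite set $Q'$ of sequences of primes whose limiting Frobenius elements in $\Gamma$ are nontrivial.
\end{lemma}

\begin{proof}
The image of $H^1(G_{F,S\cup Q},\mu_{p^i})$ in the cohomology of $F(\mu_{p^i})$ has a bounded number of generators. By Chebotarev's theorem a bounded number of primes split in $F(\mu_{p^i})$ detect all its nonzero elements. A group is not the union of two proper subgroups, so we may choose these primes non-split in a fixed layer of $FK_\infty$ not contained in $F(\mu_{p^\infty})$. A class which is trivial at these primes is trivial at $Q$. Poitou--Tate duality now gives the required homomorphisms to $\bz/p^i$.
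\end{proof}

Let $\chi$ have finite order. Form $Z(\chi\xi\eta)$ and $Y(\chi\xi\eta)$ for the set $S\cup Q\cup Q'$, using bases which lift the given ones. By Lemma \ref{leadY} and Proposition \ref{leadZ} they have no terms of degree less than $|Q|$ in $(x,y)$, and their terms of degree $|Q|$ are linear in each $a_\ell$. Divide these terms by the Euler factors of $\chi\xi$ at $Q'$, and call the results
$$f_Q(\chi)\quad\text{and}\quad g_Q(\chi)=\pm\det(D_Q\,|\,\partial b\,|\,\partial a).$$
The Euler factors just used are nonzero modulo $p$ and at non-torsion points of $\fX$. Unless otherwise stated, we take for $b$ a local basis of $\lambda$. The definition of $g_Q$ extends to all Artin representations $\rho$ and is multiplicative in $\rho$.

By Proposition \ref{reciprocity} and Corollary \ref{density} a), the restriction of $Z$ to $\lambda$ acquires the same Euler factors as $Y$ when $S$ or $c$ changes. For the same reason it satisfies the multiplicative relation corresponding to any linear relation between induced characters. Both facts hold for each $i$, and hence in the limit. The product of two families $\eta$ in independent variables shows, by Proposition \ref{leadZ} a), that $f_Q$ does not depend on $\eta$. Moreover:
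\begin{itemize}
\item[(1)] Setting $x_\ell=0$ in $f_{Q\cup\ell}$ or $g_{Q\cup\ell}$ gives $-y_\ell f_Q$ or $-y_\ell g_Q$. Also $f_\emptyset=Z$ and $g_\emptyset=Y$.
\item[(2)] For a character $\chi$ of an extension $F'/F$, use all primes above $Q$, with equal variables above each $\ell$. Then $f_Q(\chi)$ depends multiplicatively on $\Ind_{F'}^F\chi$.
\end{itemize}
Let $t$ be a parameter at $1\in\fX$, and put $r(\rho)=\sum_{v\in S}\dim\rho^{G_{F_v}}-\dim\rho^{G_F}$. Apply Lemma \ref{leadY} and Proposition \ref{leadZ} to the ideal $(t,x,y)$, after adding a place with $\chi_v\neq1$ to $S$ if $\chi\neq1$. Euler factors have at most simple zeros at $t=0$, so we get:
\begin{itemize}
\item[(3)] The polynomials $f_Q(\chi)$ and $g_Q(\chi)$ are divisible by $t^{r(\chi)}$. If $\bar f_Q(\chi)$ and $\bar g_Q(\chi)$ are the coefficients of this power, then $\bar f_Q(1)\in\bz_p^\times\cdot\bar g_Q(1)$.
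\end{itemize}
The proof of Lemma \ref{leadY} defines $\bar g_Q(\rho)$ for every $\rho$ in the same way.

\begin{lemma}\label{nonzero}
Let $\rho$ be an absolutely irreducible Artin representation of $G_F$ over a field $\kappa$, and let $\bar\xi:\Lambda\to\kappa$. The following hold for all $Q$ containing a suitable finite set.
\begin{itemize}
\item[a)] Let $\bar\xi$ lie over the generic point of $\Lambda$ or of its special fibre, or be a non-torsion point of $\fX$ at which the Euler factor at $c$ is nonzero. If the tuple $b$ is linearly independent over $\kappa$, then $g_Q(\rho)(b)\neq0$.
\item[b)] For $\bar\xi=1\in\fX$ we have $\bar g_Q(\rho)\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $V=\rho\otimes\bar\xi$. The polynomial vanishes at $a$ exactly when a Selmer group $\Sel(a)\subset H^1(G_{F,S\cup Q},V)$ is nonzero. Its local condition at $\ell$ is $a_\ell\otimes V$. In case a) the condition at $S$ is the span of $b$. In case b) the Bockstein columns enlarge it to $H^1_{an}$ at $\fp$ and to the unramified classes elsewhere. If $V$ is trivial we keep the zero condition at one place $v_0\nmid\fp$.

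For $Q=\emptyset$ this group $\Sel$ and its dual $\Sel^*$ have the same dimension $s$. Both restrict injectively to $G_{\mathsf H}$. Indeed $\Gal(\mathsf H/F)$ has open centre, so its $H^1$ vanishes on $V^*(1)$, and on $V$ if $V$ is nontrivial. If $V$ is trivial, a homomorphism on this group which is analytic at $\fp$ and unramified elsewhere is a multiple of $d\xi/dt$, and this is nonzero at $v_0$.

As $V\not\simeq V^*(1)$, the image of $G_{\mathsf H}$ spans $\Hom(\Sel,V)\oplus\Hom(\Sel^*,V^*(1))$. It is even Zariski dense. In characteristic zero its closure is a linear subspace. In characteristic $p$ the closure is stable under a torus acting with weights $1$ and $-1$, so it is again linear. Hence there are $\tau_1,\dots,\tau_s\in G_{\mathsf H}$ such that the pairing $\sum_j\langle u(\tau_j),u^*(\tau_j)\rangle$ on $\Sel\times\Sel^*$ is perfect.

Choose auxiliary primes with Frobenius elements tending to the $\tau_j$, and put $a_\ell=\phi_\ell^*+z\sigma_\ell^*$ with an indeterminate $z$. Suppose that $u$ is a primitive element of $\Sel(a)$ over $\kappa[[z]]$. Global reciprocity gives $z\sum_\ell\langle u(\phi_\ell),u^*(\phi_\ell)\rangle=0$ for all $u^*\in\Sel^*$. So $u$ modulo $z$ is a nonzero element of $\Sel$ in the kernel of the pairing, which is impossible. Nonvanishing persists for larger $Q$ by (1).
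\end{proof}

\begin{lemma}\label{irreducible}
Given finitely many characters $\chi$ of $G_F$, every $Q$ is contained in a set for which the $\bar g(\chi)$ are irreducible and pairwise non-proportional. The same holds for the $g(\chi)$ over the field of meromorphic functions on $\fX$.
\end{lemma}

\begin{proof}
We write $g$ for either polynomial. Enlarge $Q$ so that it is nonempty and there is a point $a^0$ at which no $g_Q(\chi)$ vanishes. For $\ell'\in Q$, relax the condition at $\ell'$ in $\Sel(a^0)$ and in its dual. We get lines, with bases $s_{\ell'}$ and $s^*_{\ell'}$ normalized to have determinant $1$ with $a^0_{\ell'}$. Add a new prime $\ell$. Let $s_\ell$ be the class satisfying the conditions $a^0$ with $s_\ell(\sigma_\ell)=1$. By reciprocity its localization at $\ell'$ is $\pm s^*_{\ell'}(\phi_\ell)a^0_{\ell'}$. Computing in the basis $s_{\ell'},s_\ell$, we find that the bilinear form $g_{Q\cup\ell}/g_Q(a^0)$ in $(a_{\ell'},a_\ell)$, with the other variables set to $a^0$, has determinant
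\begin{equation}\label{disc}
\pm s_{\ell'}(\phi_\ell)\,s^*_{\ell'}(\phi_\ell).
\end{equation}
The classes $s_{\ell'}$ and $s^*_{\ell'}$ define homomorphisms on $\prod_iG_{H_i}$, which are nonzero since they are nonzero at $\ell'$. For fixed $\ell'$ and varying $\chi$ they transform by distinct characters of $G_F$, so their joint image is Zariski dense. By Chebotarev's theorem we can choose $\ell$ so that the numbers \eqref{disc} are nonzero for all $\ell'$, and distinct for distinct $\chi$. The polynomials are then non-proportional. A factorization of a multilinear form partitions the primes, and by \eqref{disc} no $\ell'$ can be separated from $\ell$.
\end{proof}

\subsection{Unique factorization}\label{sec:factor}
\begin{lemma}\label{anchor}
If $F=K$, then $f_Q(\chi)$ is $g_Q(\chi)$ times a meromorphic function on $\fX$.
\end{lemma}

\begin{proof}
Consider the elliptic units with conductors supported on $S\cup Q\cup Q'$, multiplied by the Euler factor at $c$. By duality they define, in the limit, a linear form $\mathbf z$ on $H^2(\cc(\chi\xi\eta))$. Compare Kato's reciprocity law \cite[Prop.~15.9]{Kat} (see \cite[\S3]{BF}) with Proposition \ref{reciprocity}. By Corollary \ref{density}, $\mathbf z\circ\partial$ and $Z$ agree on $\lambda$ up to a smoothing factor with nonzero constant term. By the norm relations $\mathbf z$ vanishes when $x_\ell=y_\ell=0$. So its term of degree $|Q|$ is multilinear and kills the columns of $(D_Q|\partial a)$.

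The vector $\mathbf m$ of maximal minors of this matrix has the same two properties, and $\mathbf m(\partial b)=\pm g_Q$. It therefore suffices to enlarge $Q$ so that the entries of $\mathbf m$ are coprime. In the proof of Lemma \ref{irreducible}, $\mathbf m(a^0)$ is a nonzero dual class, and its restriction to $\prod G_{H_i}$ is nonzero as in Lemma \ref{nonzero}. So we may also require that it be nonzero on $\phi_\ell$. For the enlarged set, $\mathbf m(\partial\sigma_\ell^*)$ is then a nonzero multilinear form divisible by $y_\ell$. It is prime to the irreducible form $g_{Q\cup\ell}$.
\end{proof}

\begin{prop}\label{proportional}
For all $F$, $\chi$ and $Q$, the polynomial $\bar f_Q(\chi)$ is a nonzero constant times $\bar g_Q(\chi)$.
\end{prop}

\begin{proof}
Write $\sim$ for this relation. Let $X$ be a finite group of characters of $G_F$. By (2), and by (3) for $F$ and for the field cut out by $X$,
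$$\prod_{1\neq\chi\in X}\bar f_Q(\chi)\sim\prod_{1\neq\chi\in X}\bar g_Q(\chi).$$
All factors have the same degree. By Lemma \ref{irreducible} there is thus a unique permutation $\pi$ of $X$ fixing $1$ with $\bar f_Q(\chi)\sim\bar g_Q(\pi\chi)$. By (1) it works for all $Q$, and by uniqueness it does not depend on $X$. Hence $\pi\chi$ generates the same group as $\chi$. By (2), $\pi$ commutes with restriction to abelian extensions of $F$. We must show that $\pi$ is the identity.

Let $\chi$ have order $N>1$, and let $\tilde F/K$ be a Galois extension containing $F$ and splitting $\chi$. Choose a character $\chi_0$ of $G_K$ of order $N$ which is totally ramified at a prime unramified in $\tilde F$. Write $\pi(\chi_0|_{\tilde F})=\chi_0^j$. Then $\pi(\chi_0|_{F_1})=\chi_0^j$ whenever $\tilde F/F_1$ is cyclic. For any $F_1\subset\tilde F$, the trivial character of $\Gal(\tilde F/F_1)$ is a rational combination of the permutation characters of cyclic subgroups. So (2) and Lemma \ref{nonzero} b) give the same equality for all $F_1$. For $F_1=K$, Lemma \ref{anchor} shows that $j\equiv1$ modulo $N$. Thus $\pi$ fixes $\chi_0|_F$.

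Over the cyclic extension of $F$ cut out by $\chi\chi_0^{-1}$, the characters $\chi$ and $\chi_0$ coincide and still have order $N$. Hence $\pi\chi=\chi$.
\end{proof}

\subsection{Abelian subquotients}\label{sec:ab}
Let $U\subset\cg$ be open, with fixed field $F$, and let $\chi$ be a character of $U$ of finite order. Proposition \ref{proportional}, applied to the twists of $\chi$ by torsion points of $\fX$, and Corollary \ref{density} a) give
\begin{equation}\label{udef}
f_Q(\chi)=u_\chi\cdot g_Q(\chi)
\end{equation}
for a meromorphic function $u_\chi$ on $\fX$. By (1) and Lemma \ref{nonzero} it is independent of $Q$, $S$ and $c$. It is compatible with twisting by torsion points, and by (2) it is multiplicative in $\Ind_F^K\chi$.

\begin{prop}\label{abelian}
There is a unit $u_U\in\bz_p[[U^{ab}]]^\times$ with $u_\chi(\xi)=(\chi\xi)(u_U)$ for all $\chi$ and all $\xi\in\fX$. One has $Z=u_UY$ on $\lambda$ and on $\bs$.
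\end{prop}

\begin{proof}
The function $u_\chi$ is holomorphic. At torsion points this follows from (3) and Lemma \ref{nonzero} b). At any other point it follows from Lemma \ref{nonzero} a), for a suitable $c$.

It is also algebraic over $\Lambda$. Indeed, let $R$ be a valuation ring of the field of meromorphic functions which contains the fraction field of $\Lambda$. Choose a basis $b$ of $\lambda$ which is part of a basis of $\mathbb H\otimes R$. Then $f_Q(b)$ has coefficients in $R$, and by Lemma \ref{nonzero} a) some $g_Q(b)$ has a unit coefficient. So $u_\chi$ lies in every such $R$.

Let $A$ be a finite quotient of $U^{ab}$. Define $\sum h_aa\in\co(\fX)[A]$ by $\sum h_a\chi(a)=u_\chi$. By Corollary \ref{density} a), the identity \eqref{udef} remains true when $\lambda$ is replaced by $\bs$. Now $\bs$ is a free direct summand over $\ca[A]$. Evaluated on a basis of it, $f_Q$ and $g_Q$ have coefficients in $\ca_{(p)}[A]$, and by Lemma \ref{nonzero} a) some value of some $g_Q$ is a unit. Hence $|h_a|_\ca\leq1$, and Corollary \ref{density} b) gives $\|h_a\|\leq1$.

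As $A$ varies, the values at $1\in\fX$ therefore define an element $u_U\in\co_k[[U^{ab}]]$. The bounded functions $u_\chi(\xi)$ and $(\chi\xi)(u_U)$ agree at all torsion points, hence everywhere. Thus $f_Q=u_Ug_Q$ on $\bs$ and on its conjugate. Since $f_Q$ and $g_Q$ are defined over $\bz_p$, so is $u_U$. Finally, the product of the $u_\chi(1)$ over all characters of $A$ lies in $\bz_p^\times$, by (3) for the field cut out by $A$. So $u_U$ is a unit. The last assertion is the case $Q=\emptyset$.
\end{proof}

For a subgroup $U$ of $G=\Gal(H/K)$ we again write $u_U$ for the resulting unit of $\bz_p[U^{ab}]$. By Brauer induction and multiplicativity these units come from a Galois equivariant homomorphism $u$ from the character ring of $G$ to $\bar\bz_p^\times$.

\begin{prop}\label{ucong}
For every cyclic pair in $G$ one has $u_U\equiv\ver u_{U_1}$ modulo $\ft$.
\end{prop}

\begin{proof}
Let $b$ generate $\bs(\bz_p[G])$. Choose a set $Q$ of auxiliary primes of $K$ satisfying Lemma \ref{nonzero} a) for all irreducible representations of $G$ in characteristic $p$, and let $\eta$ be as in Lemma \ref{family}. Apply Proposition \ref{abelian} for each $i$, with $H$ enlarged to split $\eta_i$. In the limit we get
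$$Z_U(b)=\tilde u_UY_U(b)\quad\text{in }\ca[[x,y]][U^{ab}],\qquad\tilde u_U\in\Lambda[[x,y]][U^{ab}]^\times.$$
Comparison of the terms of degree $|Q|$ shows that $\tilde u_U$ specializes to $u_U$.

Proposition \ref{transfer} holds for this $b$, with $\ver$ acting by Frobenius on $\bz_{p^2}$. To see this, write $\bz_{p^2}$ as a quotient of $\bz_p[\mu_{p^2-1}]$. Modulo a power of $p$ and an open subgroup of $\Gamma_2$, the class $b$ becomes integral after multiplication by a power of $\gamma-1$, for a generator $\gamma$ of $\Gamma_1$. The resulting factors on the two sides are congruent and can be cancelled.

By the choice of $Q$, the norm of $Y_U(b)$ to $\ca[[x,y]]$ is nonzero modulo $p$. So $Y_U(b)$ is not a zero divisor on $\hat H^0(P,-)$. Cancelling it and specializing gives $u_U\equiv\pm\ver u_{U_1}$. The augmentations of $u_U$ and $u_{U_1}$ come from the determinants of the image of $u_V$ in $\bz_p[P]$. By the first part of Proposition \ref{transfer} they are congruent modulo $|P|$, so the sign may be omitted.
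\end{proof}

\subsection{Proof of Theorem \ref{mc}}\label{sec:nonab}
Congruences for cyclic pairs do not in general characterize determinants. The next two lemmas show that they suffice after the group is enlarged.

\begin{lemma}\label{cover}
Let $\Delta=\Gal(F'/F)$ be a $p$-group. There is a finite abelian $p$-extension of $F'$, Galois over $F$ with group $\tilde\Delta$, with the following property. The centralizer of every element outside $A=\ker(\tilde\Delta\to\Delta)$ has cyclic image in $\Delta$.
\end{lemma}

\begin{proof}
By compactness it is enough to treat the maximal abelian pro-$p$ extension. Let $\tilde g$ have image $g\neq1$, and let $J$ be the image of its centralizer. Let $U\subset V$ be the preimages of $\langle g\rangle\subset J$. Since $F$ is totally imaginary, the transfer $V^{ab}\to(U^{ab})^V$ is surjective \cite[(3.6.4), (10.2.3)]{NSW}. So $g$ is a transfer from $J$. As $g$ is central in $J$, this means $g=h^{[J:\langle g\rangle]}$ for some $h\in J$. Then $h$ has order $|J|$.
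\end{proof}

\begin{lemma}\label{log}
Let $\tilde\Delta\to\Delta$ be as in Lemma \ref{cover}, and let $\co/\bz_p$ be finite unramified, with Frobenius $\varphi$. Let $u$ be a homomorphism on the character ring of $\tilde\Delta$ which gives a unit $u_U\in\co[U^{ab}]^\times$ for every subgroup $U$. Suppose that $u_U\equiv\ver u_{U_1}$ modulo $\ft$ for all cyclic pairs, where $\ver$ acts on $\co$ by $\varphi$. Then $u|_\Delta\in\Det(\co[\Delta]^\times)$.
\end{lemma}

\begin{proof}
We use the logarithm of Oliver and Taylor, $\Log=(1-\Phi/p)\log$ with $\Phi(ag)=\varphi(a)g^p$. Its values are linear combinations of conjugacy classes. We need the following facts \cite[Ch.~6]{Ol}.
\begin{itemize}
\item[a)] It is integral on units of group rings, and its kernel there consists of units with torsion determinant. An integral element lies in its image if this is so in the maximal abelian quotient.
\item[b)] It carries restriction to $U$ to the map $\Res'_U(ag)=\sum\varphi^i(a)\,x^{-1}g^{p^i}x$. The sum runs over the orbits of $g$ on the cosets $xU$, and $p^i$ is the length of the orbit.
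\end{itemize}
Put $\nu=\Log u$. For a cyclic pair, let $\Psi$ be $\Tr_P$ of the part of $\Res'_V\nu$ supported on $U$, projected to $U^{ab}$. Put $w=u_U/\ver u_{U_1}\in1+\ft$, and let $\mathsf N$ be the composite of $U^{ab}\to U_1^{ab}$ with $\ver$. In $\Log w$ the contributions of classes outside $U$ cancel, and b) gives
\begin{equation}\label{psi}
\Log w=(1-\mathsf N/p)\Psi.
\end{equation}
The operator $1-\mathsf N/p$ is injective, so $\Psi$ depends only on $w$, and does so additively.

We claim that $\Psi\in\ft$ for all $w\in1+\ft$. If $w$ is a constant, then $\Psi=\log w\in|P|\co$. Next, the unit $1+y\sum_{g\in P}g$ of $\co[U^{ab}\rtimes P]$ has
$$w=(1+\Tr_Py)/\mathsf N(1+\Tr_Py),$$
and for it $\Psi\in\ft$ by a) and \eqref{psi}. A power of $\mathsf N$ takes constant values, so these two kinds of elements generate $1+\ft$. This proves the claim.

We now show that the coefficient of $\nu$ at $\tilde g\notin A$ is integral, by descending induction on the order of the image of $\tilde g$ in $\Delta$. Let $U=\langle\tilde g\rangle A$, and let $V$ be generated by $A$ and the centralizer of $\tilde g$. Then $V/U$ is cyclic, and $\tilde g[U,U]$ is a single conjugacy class of $V$. The coefficient of $\Res'_V\nu$ at this class is integral, by a) if $V=U$ and by the claim otherwise. By b) it equals the coefficient of $\nu$ at $\tilde g$ plus contributions from elements whose images have larger order. This completes the induction. The sum of all coefficients of $\nu$ is integral as well, so $\Log(u|_\Delta)$ is integral.

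By a) we can divide $u|_\Delta$ by a determinant so that $\Log u=0$ and $u_\Delta=1$. The congruences are preserved, by Proposition \ref{transfer}. Each $u_U$ is then torsion, hence of the form $\zeta g$ with $\zeta\in\co$ a root of unity and $g\in U^{ab}$ \cite[Ch.~7]{Ol}. Suppose that $U$ has index $p$ in $U_1$ and that $u_{U_1}=1$. The congruence gives $g=1$. Also $\zeta=1$, since $\zeta$ is the product of the values of $u_{U_1}$ at the characters of $U_1/U$. By induction all $u_U$ equal $1$, and so $u=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mc}]
Let $G$ be a finite quotient of $\cg$. The homomorphism $u$ defines a class in $K_0(\bz_p[G],\bq_p)_{tors}$, which vanishes exactly when $u\in\Det(\bz_p[G]^\times)$. By \cite[Prop.~9]{GRW} this can be tested on the $p$-elementary subquotients $B\times\Delta$ of $G$, where $B$ is cyclic of order prime to $p$.

Enlarge $H$, adjusting $S$ and $c$ and lifting the bases, so that $B\times\tilde\Delta$ is a subquotient of $\Gal(H/K)$. The ring $\bz_p[B]$ is a product of unramified rings $\co$, and the transfer acts on it by Frobenius. By Propositions \ref{abelian} and \ref{ucong}, Lemma \ref{log} applies to each factor. Hence the set of units of $\bz_p[G]$ with determinant $u$ is nonempty.

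These sets are compact. So there is $\mathbf u\in\bz_p[[\cg]]^\times$ whose determinant over each open subgroup $U$ is $u_U$. Multiply a row of $D$ by $\mathbf u$. By Proposition \ref{abelian} we then have $Y=Z$ on $\lambda$. Every character of weight one is $\psi_0$ times a character of finite order, and at $\psi_0$ the fibre of $\lambda$ is $H^1_f$. Proposition \ref{reciprocity} now gives \eqref{eq:mc}. By Proposition \ref{reduction} this also proves Theorem \ref{main}.
\end{proof}

\end{document}
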